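\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{remar}[prop]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\Fbar}{\overline{\mathbb F}}
\newcommand{\HH}{\mathfrak H}
\newcommand{\OO}{\mathcal O}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fd}{\mathfrak d}
\newcommand{\ff}{\mathfrak f}
\newcommand{\pp}{\mathfrak p}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Pic}{\mathrm{Pic}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}
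\title[Curves on Hilbert modular varieties]{Rational and elliptic curves on Hilbert modular varieties in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hilbert modular varieties of a totally real field $F\neq\Q$, of root discriminant at least $10^6$, are not uniruled in any characteristic $p$ such that $\cos(2\pi/p)\notin F$. The same holds for all but finitely many $F$ of odd narrow class number, taking all degrees together. The prime $p$ may ramify in $F$. When only one prime of $F$ divides $p$, the rational and elliptic curves all lie in a proper closed subset.

These statements follow from a height inequality, uniform in $p$, for abelian varieties with real multiplication over function fields.
\end{abstract}

\maketitle

\section{Background and motivation}
Hirzebruch, Van de Ven and Zagier \cite{HZ} for surfaces, and Tsuyumine \cite{Ts} in higher dimension, showed that most complex Hilbert modular varieties are of general type. Rousseau and Touzet \cite{RT} went further: with finitely many exceptions in each dimension, the rational and elliptic curves lie in a proper closed subset, as Lang's conjecture predicts.

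In characteristic $p$, being of general type does not even prevent unirationality. Shioda's Fermat surfaces \cite{Sh} are of general type, yet become unirational modulo infinitely many primes. An inseparable parametrisation kills pluricanonical forms, so they give no obstruction. This raises the question whether a Hilbert modular variety of large discriminant can become unirational, or uniruled, modulo some prime. B.~Church \cite{Ch} has announced that many Hilbert modular varieties in positive characteristic are not covered by rational or elliptic curves, using methods modelled on complex hyperbolicity. That is the closest work known to us. We have not seen a written account, so cannot compare hypotheses. Our aim is an answer that is uniform in the characteristic, in its splitting behaviour, and in the dimension.

Let $F$ be totally real of degree $n\geq 2$, with ring of integers $\OO$ and discriminant $D$. For a fractional ideal $\fc$, a \emph{$\fc$-polarised abelian variety} is an abelian variety $A$ of dimension $n$, with an action of $\OO$ and a symmetric, positive, $\OO$-linear isomorphism $A\otimes_{\OO}\fc\simeq A^{\vee}$. By Deligne and Pappas \cite{DP}, their moduli stack is flat over $\Z$, with normal, irreducible geometric fibres. Let $Y_{\fc}$ be the coarse space of the fibre over $\FF_p$. We call $F$ \emph{admissible} if either
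\begin{enumerate}
\item[(a)] $D^{1/n}\geq 10^6$, or
\item[(b)] the narrow class number of $F$ is odd, and $D\geq D_0$.
\end{enumerate}
Here $D_0$ is an effective absolute constant, obtained in \S 6. In each degree, all but finitely many fields satisfy (a). Among the fields of odd narrow class number, of whatever degree, all but finitely many satisfy (b).

Throughout, $k$ is an algebraically closed field of characteristic $p$, and $K$ is the function field of a smooth projective curve $C/k$ of genus $g$. For $A/K$ we have the Kodaira--Spencer map
$$\theta_A: H^0(A,\Omega^1_A)\rightarrow \mathrm{Lie}(A^{\vee})\otimes\Omega^1_{K/k}.$$
Let $\omega$ be the determinant of the Hodge bundle. The stable height is $h(A)=\deg(\omega)/\deg(C'/C)$, computed on any cover $C'$ over which $A$ is semistable. It is positive unless $A$ is isotrivial \cite[Chapter V]{FC}.

If $A$ is ordinary and the ideal $\fb$ divides a power of $p$, let $\Phi_{\fb}(A)$ be the quotient of $A$ by the connected part of $A[\fb]$. This defines the partial Frobenius morphisms $\Phi_{\fb}:Y_{\fc\fb^{-1}}^{\mathrm{ord}}\rightarrow Y_{\fc}^{\mathrm{ord}}$ between ordinary loci. They account for every degeneracy of $\theta_A$.

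\begin{thm}\label{KS}
Let $F$ and $p$ be arbitrary, and let $A/K$ be $\fc$-polarised, ordinary and not isotrivial. Then $A\simeq\Phi_{\fb}(A')$, for some $\fb$ and some $\fc\fb^{-1}$-polarised $A'/K$ such that $\theta_{A'}$ is bijective.
\end{thm}

Say that $A/K$ is \emph{tame} if, at each place, it becomes semistable over a local extension of degree prime to $p$.

\begin{thm}\label{main}
Let $F$ be admissible and $p$ any prime. For each $\fc$ there is a proper closed subset $Z_{\fc}\subset Y_{\fc}$ with the following property. Suppose that $A/K$ is $\fc$-polarised, ordinary and tame, that $\theta_A$ is bijective, and that the moduli point of $A$ is not in $Z_{\fc}$. Then
$$h(A)\leq 11\,n\,(g-1).$$
\end{thm}

\begin{cor}\label{maincor}
Let $F$ be admissible, and suppose that $\cos(2\pi/p)\notin F$.
\begin{enumerate}
\item The curves of geometric genus at most $1$ on $Y_{\fc}\otimes k$ lie in a countable union of proper closed subsets, independent of $k$. In particular, $Y_{\fc}\otimes\Fbar_p$ is neither uniruled nor unirational.
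\item If only one prime of $F$ divides $p$, these curves lie in a single proper closed subset.
\end{enumerate}
For the moduli spaces with full level $N\geq 3$, both statements hold for every $p\nmid N$.
\end{cor}

\begin{proof}
Take such a curve, not contained in the non-ordinary locus, and let $K$ be its function field. By Lemma \ref{CM} below, its geometric generic point has automorphism group $\{\pm1\}$. Since $H^2(K,\{\pm1\})=0$, the point comes from some $A/K$.

We check that $A$ is tame. Because $\OO$ acts, its potential reduction at any place is either toric or good. In the toric case, inertia acts on the character lattice through a finite subgroup of $\OO^{\times}$, so a quadratic extension suffices, and $p\neq 2$. In the good case, the Galois group of the minimal extension embeds in the automorphism group of the $\fc$-polarised special fibre. Any such automorphism $\zeta$ satisfies $\zeta+\zeta^{-1}\in F$, so none has order $p$. With full level $N\geq3$, the variety $A/K$ is given, and is semistable by Raynaud's criterion.

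Write $A\simeq\Phi_{\fb}(A')$ as in Theorem \ref{KS}. Then $A'$ is tame and $h(A')>0$. As $g\leq 1$, Theorem \ref{main} puts $A'$ in $Z_{\fc\fb^{-1}}$. So our curve lies in the closure of the image under $\Phi_{\fb}$ of the ordinary part of $Z_{\fc\fb^{-1}}$. These closures have dimension less than $n$, and there are countably many of them. A uniruled variety has a rational curve through each point of a dense open set, so taking $k$ uncountable gives (1).

Multiplication by $p$ identifies the moduli problems for $\fc$ and $p\fc$, and we may take $Z_{p\fc}=Z_{\fc}$. Then $\Phi_{(p)}$ is the Frobenius of $Y^{\mathrm{ord}}_{\fc}$, which preserves closed subsets defined over $\FF_p$. Hence only the $\fb$ not divisible by $p$ are needed. In the situation of (2) there are finitely many of these.
\end{proof}

\begin{remar}
The condition $\cos(2\pi/p)\notin F$ holds for all $p>2n+1$, whether or not $p\mid D$, and for all $p\geq5$ not dividing $D$. For an admissible quadratic field with $D>5$ it says that $p\geq5$. We prove nothing at level one for the remaining primes, which always include $2$ and $3$. Nor do we treat fields having both small root discriminant and even narrow class number.
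\end{remar}

\begin{remar}
Part (2) fails without its hypothesis. Let $n=2$ and $(p)=\pp_1\pp_2$, and let $E/k(j)$ be an elliptic curve of invariant $j$. As $a$ runs through the multiples of the narrow class number, the varieties $\Phi_{\pp_1^a}(E\otimes_{\Z}\OO)$ define rational curves on one Hilbert modular surface. On the $a$-th curve, the degrees of the two summands of the Hodge bundle have ratio $p^a$. So the curves are distinct, and their union is Zariski dense.
\end{remar}

Theorem \ref{KS} is proved in \S 2. Removing Frobenius in order to restore a Kodaira--Spencer map is a device familiar from the work of Szpiro \cite{Sz}. For the relation between partial Frobenius maps and the tautological foliations, see Goren and de Shalit \cite{GdS}.

We sketch the proof of Theorem \ref{main} in \S 3. Its geometric part occupies \S 4. The modular form it requires is constructed in \S 5 in case (a), and in \S 6 in case (b).

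\section{Proof of Theorem \ref{KS}}

\subsection{Extra endomorphisms}
\begin{lem}\label{CM}
Let $A$ be an ordinary $\fc$-polarised abelian variety over an algebraically closed field of characteristic $p$. If $\End_{\OO}(A)\neq\OO$, then $A$ is defined over $\Fbar_p$.
\end{lem}
\begin{proof}
The centraliser of $F$ in $\End(A)\otimes\Q$ is semisimple and larger than $F$, so it contains a commutative semisimple $\Q$-algebra of dimension $2n$. By a theorem of Grothendieck \cite{Oo}, $A$ is then isogenous to an abelian variety $B$ defined over $\Fbar_p$. Since $B$ is ordinary, each of its finite subgroup schemes is a product of an \'etale and a multiplicative one, and is defined over $\Fbar_p$. So $A$ descends to $\Fbar_p$. Its additional structure descends by rigidity of homomorphisms.
\end{proof}

We say that a finite commutative group scheme $G$ over a field \emph{splits} if its connected-\'etale sequence does. This happens precisely when $G_{\mathrm{red}}\rightarrow G^{\text{\'et}}$ is an isomorphism. The splitting is therefore unique, and it exists as soon as it exists over some separable extension, algebraic or not.

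\begin{lem}\label{nonsplit}
For $A/K$ as in Theorem \ref{KS}, and each $\pp\mid p$, some $A[\pp^e]$ does not split.
\end{lem}
\begin{proof}
Suppose that they all split. First let $k=\Fbar_p$. Then $A$ is defined over a global function field $K_0$ with $K=K_0\Fbar_p$, and the splittings descend to $K_0$. They give an idempotent endomorphism of $A[\pp^{\infty}]$ that commutes with $\OO$ and does not lie in $\OO_{\pp}$. By de Jong's theorem \cite[Theorem 2.6]{dJ}, we have $\End(A)\otimes\Z_p\simeq\End(A[p^{\infty}])$ over any field finitely generated over $\FF_p$. Hence $\End_{\OO}(A)\neq\OO$, and $A$ is isotrivial by Lemma \ref{CM}, a contradiction.

For general $k$, spread $A$ out to an ordinary abelian scheme over a smooth family $\mathcal C\rightarrow T$ of geometrically connected affine curves. Here $T$ is a normal $\Fbar_p$-variety whose function field lies in $k$. After shrinking $T$, the restriction to every fibre is non-isotrivial. For each $e$, the splitting is defined over the function field of $\mathcal C\times_TT_e$, for some normal finite cover $T_e$ of $T$. A rational section of a finite morphism to a normal scheme is regular, so the splitting extends over $\mathcal C\times_TT_e$. Thus every $A[\pp^e]$ splits on any closed fibre, and we are back in the first case.
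\end{proof}

\subsection{Serre--Tate parameters}
Choose a point of $C$ at which $A$ has good ordinary reduction, with local parameter $t$, and put $U=1+tk[[t]]$. This is a torsion-free, $p$-adically separated $\Z_p$-module. Over $k[[t]]$, the group $A[\pp^{\infty}]$ is an extension of $F_{\pp}/\OO_{\pp}$ by $\mu_{p^{\infty}}\otimes_{\Z_p}\OO_{\pp}$. Its class is an element
$$q_{\pp}(A)\in U\otimes_{\Z_p}\OO_{\pp},$$
well defined up to $\OO_{\pp}^{\times}$. By Kummer theory, $A[\pp^e]$ splits over $k((t))$ if and only if $\pp^e$ divides $q_{\pp}(A)$. As $k((t))/K$ is separable, this is also the condition for it to split over $K$. So $q_{\pp}(A)\neq0$, by Lemma \ref{nonsplit}.

Suppose that $\pp$ divides $q_{\pp}(A)$. Then $H=A[\pp]_{\mathrm{red}}$ is an \'etale, $\OO$-stable, maximal isotropic subgroup of $A[\pp]$. The abelian variety $A_1=(A/H)\otimes_{\OO}\pp$ is $\fc\pp^{-1}$-polarised, and $\Phi_{\pp}(A_1)\simeq A$. On parameters, $\Phi_{\pp}$ multiplies $q_{\pp}$ by a uniformiser and leaves the others unchanged. After finitely many such steps we obtain $A\simeq\Phi_{\fb}(A')$, with $q_{\pp}(A')$ not divisible by $\pp$ for any $\pp\mid p$.

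\subsection{The Kodaira--Spencer map}
Over $k[[t]]$, the source and target of $\theta_{A'}$ are free of rank one over $\OO\otimes_{\Z}k[[t]]$. By Katz \cite[Theorem 3.7.1]{K2}, the map is multiplication by the logarithmic differential of the Serre--Tate parameter. It is therefore bijective over $k((t))$ provided that
$$(\dlog\otimes\tau)(q_{\pp}(A'))\neq0$$
for every $\pp\mid p$ and every embedding $\tau:\OO/\pp\rightarrow k$.

The image of $q_{\pp}(A')$ in $(U/U^p)\otimes_{\FF_p}\OO/\pp$ is non-zero. So it is enough to show that $\dlog:(U/U^p)\otimes_{\FF_p}k\rightarrow k[[t]]\,dt$ is injective. If it is not, take a shortest relation $\sum c_j\dlog u_j=0$, with $c_1=1$ and the $u_j$ independent in $U/U^p$. The Cartier operator gives $\sum c_j^{1/p}\dlog u_j=0$. Subtracting, we find that every $c_j$ lies in $\FF_p$. This is impossible, since the kernel of $\dlog$ on $U$ is $U^p$. Theorem \ref{KS} follows.

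\section{An outline of the proof of Theorem \ref{main}}

On the moduli space, $\det\theta$ is a section of $\mathrm{Sym}^n\Omega^1\otimes\omega^{-2}$. Over $\C$ it is a non-zero constant times $d\tau_1\cdots d\tau_n$, in the usual coordinates on $\HH^n$. Let $r$ be a large integer, put $\ell=11r$, and let $f$ be a Hilbert modular form of parallel weight $20r$. Then
$$s=f\cdot(\det\theta)^{\ell}$$
is a section of $\mathrm{Sym}^{n\ell}\Omega^1\otimes\omega^{-2r}$. Symmetric differentials of this shape are the ones used over $\C$ in \cite{RT}. Under the hypotheses of Theorem \ref{main}, with $Z_{\fc}$ the zero locus of $f$ modulo $p$, the restriction of $s$ to $C$ is non-zero. If it has no poles, taking degrees gives the theorem.

Poles can occur only where $C$ meets a cusp or an elliptic fixed point. We prevent them by making certain Fourier and Taylor coefficients of $f$ vanish. A coefficient that is zero stays zero modulo every prime, and this is the source of the uniformity in $p$.

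We find $f$ by comparing the number of conditions with the dimension of the space of forms, in the manner of Tai \cite{Ta} and Tsuyumine \cite{Ts}. For case (a), a rough count at the cusps is enough. For case (b) we count one boundary direction at a time. The comparison is then essentially between $D$ and $(\frac{11}{10}\cdot2\pi^2e)^n$. Here the constant is just below $59.03$, while Odlyzko's asymptotic lower bound for totally real root discriminants is about $60.8$.

\section{Symmetric differentials in characteristic $p$}

\subsection{The vanishing conditions}
Fix $\fc$. The complex moduli space is $\Gamma\backslash\HH^n$, where $\Gamma$ is the stabiliser in $\SL_2(F)$ of an $\OO$-lattice $L\subset F^2$. Its cusps are indexed by the ideal classes $[\fa]$. The lattice of translations at a cusp is $M=\fa^{-2}M_0$, for a fractional ideal $M_0$ depending only on $\fc$. The Fourier coefficients $c(\xi)$ of $f$ are indexed by $0$ and the totally positive elements of the trace dual $M^{\vee}$. They satisfy $c(\varepsilon^2\xi)=c(\xi)$ for $\varepsilon\in\OO^{\times}$. Our first condition is as follows.
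\begin{enumerate}
\item[(C)] At every cusp, $c(\xi)=0$ whenever $\tr(\xi\nu)<n\ell$ for some totally positive $\nu\in M$.
\end{enumerate}

Call $\gamma\in\Gamma$ \emph{elliptic} if it has finite order and is not $\pm1$. It then has a unique fixed point $a\in\HH^n$. Put $z_j=(\tau_j-a_j)/(\tau_j-\overline{a}_j)$, so that $\gamma^*z_j=e^{2\pi ix_j}z_j$ with $0<x_j<1$. Give both $z_j$ and $dz_j$ the weight $x_j$. The second condition is this.
\begin{enumerate}
\item[(E)] For every elliptic $\gamma$, each monomial in the expansion of $f$ in $z_1,\ldots,z_n$ has weight at least $\ell\sum_j(1-x_j)$.
\end{enumerate}
For a given $\gamma$, this depends only on its conjugacy class in $\Gamma$. It says that each monomial of $s$ has weight at least $n\ell$.

\begin{prop}\label{exist}
If $F$ is admissible and $r$ is sufficiently large, there is a non-zero holomorphic modular form $f$ for $\Gamma$, of parallel weight $20r$, satisfying (C) and (E).
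\end{prop}

This is proved in \S\S 5 and 6. In the rest of this section we deduce Theorem \ref{main}.

\subsection{Reduction modulo $p$}
Fix an isomorphism $\overline{\Q}_p\simeq\C$. By Koecher's principle $f$ is algebraic, so it is defined over a finite extension of $\Q_p^{\mathrm{nr}}$, which we take to contain all the conjugates of $F$. Let $W$ be its ring of integers. The Deligne--Pappas stack over $W$ is normal, with integral special fibre. After scaling, $f$ is therefore regular over $W$ and non-zero on the special fibre. Let $Z_{\fc}$ be the image in $Y_{\fc}$ of its zero locus there.

Choose $N\geq3$ prime to $p$, and let $X/W$ be the Pappas--Rapoport model of $\Gamma(N)\backslash\HH^n$ \cite{PR}, \cite[\S 2]{RX}. It is a smooth scheme over $W$, even when $p\mid D$, and $\Gamma/\Gamma(N)$ acts on it. It is projective over the Deligne--Pappas model of level $N$, and isomorphic to it over the generic fibre and over the ordinary locus. A polarisation of degree prime to $p$ identifies the Hodge bundles of the universal abelian scheme and its dual. Thus $s$ is a regular section of $\mathrm{Sym}^{n\ell}\Omega^1_{X/W}\otimes\omega^{-2r}$.

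Now let $A/K$ be as in Theorem \ref{main}, so that
$$s(A)=f(A)(\det\theta_A)^{\ell}\in(\Omega^1_{K/k})^{\otimes n\ell}\otimes\omega^{-2r}$$
is non-zero. At a point $P\in C$ with local parameter $t$, define $\ord_P\,s(A)\in\Q$ using $dt$ and a generator of $\omega$ on a semistable model, with $\ord_P(t)=1$. Then
\begin{equation}\label{degree}
\sum_P\ord_P\,s(A)=n\ell(2g-2)-2r\,h(A).
\end{equation}

\begin{lem}\label{toric}
If $A$ has potentially toric reduction at $P$, then $\ord_P\,s(A)\geq0$.
\end{lem}
\begin{proof}
A quadratic twist of $A$ over $k((t))$ has split toric reduction. Twisting does not alter $s(A)$, because $\omega$ occurs to an even power. So we may assume that $A$ is a specialisation of the Tate abelian variety at one of the cusps \cite{Ra}, \cite[\S 1.1]{K1}. Its periods are given by a homomorphism $q:M^{\vee}\rightarrow k((t))^{\times}$, with $\ord_P\,q(\xi)=\tr(\xi\nu)$ for some totally positive $\nu\in M$.

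In terms of the canonical generator of $\omega$, the value $f(A)$ is obtained by reducing the $q$-expansion of $f$ and substituting these periods. By (C), it has order at least $n\ell$. The entries of $\theta_A$ are logarithmic differentials of periods \cite[III.9]{FC}, so $\det\theta_A$ has a pole of order at most $n$.
\end{proof}

\begin{lem}\label{good}
If $A$ has potentially good reduction at $P$, then $\ord_P\,s(A)\geq0$.
\end{lem}
\begin{proof}
By tameness, $A$ has good reduction over $k[[v]]$, where $v^m=t$ and $p\nmid m$. A choice of level structure gives a morphism $\varphi:\mathrm{Spec}\,k[[v]]\rightarrow X$. The lift to $X$ exists by properness, and is unique because $A$ is ordinary. Let $\sigma$ multiply $v$ by the reduction of $e^{2\pi i/m}$. Then $\varphi\circ\sigma=\rho\circ\varphi$ for some $\rho\in\Gamma/\Gamma(N)$ of order dividing $m$. If $\rho=\pm1$, then $\varphi$ factors through $\mathrm{Spec}\,k[[t]]$, and the lemma follows from the regularity of $s$ on $X$.

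Suppose that $\rho\neq\pm1$. Its order is prime to $p$, so its fixed scheme is smooth over $W$. Its complex fixed points are isolated, so the fixed scheme is \'etale over $W$. The closed point of $\varphi$ therefore lies on a $W$-section fixed by $\rho$. The complex point of this section comes from the fixed point of an elliptic $\gamma\in\Gamma$ lifting $\rho$. Let $z_j$ and $x_j$ be attached to $\gamma$ as above. By averaging, we may choose local generators $u_1,\ldots,u_n$ of the ideal of the section such that $\rho^*u_j=e^{2\pi ix_j}u_j$. Give $u_j$ and $du_j$ the weight $x_j$.

Over $\C$, expand $z_j$ as a power series in $u_1,\ldots,u_n$. Each monomial that occurs has positive weight congruent to $x_j$ modulo $1$, hence weight at least $x_j$. The same follows for $dz_j$. Now expand $s$ in the $u_j$ and $du_j$, using any local generator of $\omega$ on $X$. The coefficients lie in $W$, and by (E) every monomial that occurs has weight at least $n\ell$.

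The exponents of $v$ in $\varphi^*u_j$ are positive and congruent to $mx_j$ modulo $m$. Hence $\varphi^*u_j$ is divisible by $t^{x_j}$, and $\varphi^*du_j$ by $t^{x_j}\,dt/t$. It follows that $s(A)$ is divisible by $t^{n\ell}(dt/t)^{n\ell}=(dt)^{n\ell}$.
\end{proof}

By Lemmas \ref{toric} and \ref{good}, the right-hand side of \eqref{degree} is non-negative. Since $\ell=11r$, this says that $h(A)\leq11n(g-1)$.

\section{Counting conditions on a Hilbert modular form}

Write $h_F$, $R$ and $\kappa=2^{n-1}h_FR/\sqrt{D}$ for the class number, the regulator and the residue of $\zeta_F$ at $1$. All asymptotics in this section are for fixed $F$, as $r\rightarrow\infty$. By Shimizu's formula \cite{Shi}, the space of forms of weight $20r$ has dimension asymptotic to $2|\zeta_F(-1)|(10r)^n$. The functional equation gives $|\zeta_F(-1)|=D^{3/2}\zeta_F(2)(2\pi^2)^{-n}$. So the dimension is at least $(V+o(1))\ell^n$, where
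\begin{equation}\label{dim}
V=2D^{3/2}c^{-n},\qquad c=\tfrac{11}{5}\pi^2<21.72,\qquad ce<59.03.
\end{equation}
Let $N_C$ and $N_E$ be the upper limits of the numbers of linear conditions in (C) and (E), divided by $\ell^n$. Proposition \ref{exist} will follow from the inequality $N_C+N_E<V$.

Fix $\eta$ with $0<\eta\leq\frac12$, and put $\mathcal Z=\zeta_F(1+\eta)$.

\begin{lem}\label{Lvalues}
We have
$$\kappa\leq D^{\eta/2}\mathcal Z,\qquad -\frac{\zeta_F'}{\zeta_F}(1+\eta)\leq\frac12\log D+1+\frac1{\eta}.$$
If $E/F$ is a CM extension, with character $\chi$ and relative discriminant $\fd$, then
$$L(1,\chi)\leq(D\,\Nm\fd)^{\eta/2}L(1+\eta,\chi).$$
\end{lem}
\begin{proof}
Put $\Gamma_{\R}(y)=\pi^{-y/2}\Gamma(y/2)$. The functions
$$y(y-1)D^{y/2}\Gamma_{\R}(y)^n\zeta_F(y)\quad\text{and}\quad(D\,\Nm\fd)^{y/2}\Gamma_{\R}(y+1)^nL(y,\chi)$$
are entire of order one and invariant under $y\mapsto1-y$, with all their zeros in the critical strip. By the Hadamard factorisation, they increase for real $y\geq1$. Since $\Gamma_{\R}(1)=1$ and $\Gamma_{\R}$ decreases on $[1,3]$, the three inequalities follow.
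\end{proof}

\begin{lem}\label{cuspcount}
We have $N_C\leq D^{1+\eta/2}\mathcal Z$. If the narrow class number is odd, then also $N_C\leq2e^nD^{1/2+\eta}\mathcal Z$.
\end{lem}
\begin{proof}
We may ignore the $h_F$ constant terms. The lattice $M^{\vee}$ has covolume $(\Nm(M)\sqrt D)^{-1}$. Totally positive vectors of norm at most $T$, taken modulo squares of units, fill a volume $2^{n-1}RT$. Fix $B\geq1$. Summing over the cusps, the number of orbits of $\xi$ with $\Nm(\xi)\Nm(M)<\ell^n/B$ is asymptotic to
\begin{equation}\label{smallnorm}
2^{n-1}h_FR\sqrt D\,\ell^n/B=D\kappa\,\ell^n/B.
\end{equation}
If $\tr(\xi\nu)<n\ell$, the inequality of the means gives $\Nm(\xi)\Nm(M)\Nm(I)<\ell^n$, where $I$ is the integral ideal $\nu M^{-1}$. So \eqref{smallnorm} with $B=1$, together with Lemma \ref{Lvalues}, proves the first bound.

For the second, take $B=D$. Then \eqref{smallnorm} accounts for all $\nu$ with $\Nm(I)\geq D$, and contributes $\kappa$. When the narrow class number is odd, totally positive units are squares, and each narrow class contains the lattice $M$ of exactly one cusp. Each $I$ then arises from one cusp and one $\nu$, up to squares of units. For this $\nu$, the number of totally positive $\xi\in M^{\vee}$ in the simplex $\tr(\xi\nu)<n\ell$ is asymptotic to
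$$\frac{(n\ell)^n\sqrt D}{n!\,\Nm(I)}\leq\frac{e^n\sqrt D}{\Nm(I)}\,\ell^n.$$
Finally, $\sum_{\Nm(I)<D}\Nm(I)^{-1}\leq D^{\eta}\mathcal Z$.
\end{proof}

\begin{lem}\label{ellcount}
We have $N_E\leq2^{10}n^6e^n4^{n\eta}D^{(1+\eta)/2}\mathcal Z$.
\end{lem}
\begin{proof}
One conjugacy class of elliptic elements contributes
\begin{equation}\label{oneclass}
\frac{\bigl(\sum_j(1-x_j)\bigr)^n}{n!\prod_jx_j}\leq e^n\prod_j\frac{e^{-x_j}}{x_j}.
\end{equation}
The trace of an elliptic $\gamma$ is $b=\zeta+\zeta^{-1}$, where $\zeta$ is a root of unity generating a CM extension $E/F$. Define the \emph{signature} of $\gamma$ to be the list of signs, at the real places, of the definite form $v\mapsto\det(v,\gamma v)$. The trace and signature determine the $x_j$. Changing the $j$-th sign replaces $x_j$ by $1-x_j$, and $\Nm(4-b^2)=\prod_j4\sin^2(\pi x_j)$. Write $(4-b^2)\OO=\fd\ff_0^2$, with $\fd$ and $\chi$ as in Lemma \ref{Lvalues}.

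Fix a trace and a signature. A conjugacy class is determined by the isomorphism class of the pair $(\Lambda,\psi)$, where $\Lambda\subset E$ is $L$ viewed as an $\OO[\zeta]$-lattice, and $\psi$ is the resulting isomorphism $\bigwedge^2_{\OO}\Lambda\simeq\bigwedge^2_{\OO}L$. The lattice $\Lambda$ is invertible over its multiplier ring $\OO_{\ff}=\OO+\ff\OO_E$, where $\ff\mid\ff_0$. Any other pair with the same $\ff$ has the form $(J\Lambda,\alpha^{-1}\psi)$, where $J$ is an invertible $\OO_{\ff}$-ideal and $\alpha$ is a totally positive generator of $\Nm_{E/F}J$. Multiplying $\alpha$ by the square of a unit gives an isomorphic pair. By class field theory, the norm from $\Pic(\OO_{\ff})$ to the narrow class group of $F$ has cokernel of order at most $2$. So the number of pairs with this $\ff$ is at most
$$\frac{2\,\#\Pic(\OO_{\ff})}{h_F}\leq\frac{2h_E}{h_F}\,\Nm\ff\prod_{\pp\mid\ff}\Bigl(1-\frac{\chi(\pp)}{\Nm\pp}\Bigr).$$
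If $w_E$ is the number of roots of unity in $E$, the class number formula gives
$$h_E/h_F\leq2w_E(2\pi)^{-n}(D\,\Nm\fd)^{1/2}L(1,\chi).$$

Put $\lambda_{\pp}(y)=(1-\chi(\pp)\Nm\pp^{-y})/(1-\Nm\pp^{-y})$. Summing a geometric series at each prime, we get
$$\sum_{\ff\mid\ff_0}\Nm\ff\prod_{\pp\mid\ff}\Bigl(1-\frac{\chi(\pp)}{\Nm\pp}\Bigr)\leq\Nm\ff_0\prod_{\pp\mid\ff_0}\lambda_{\pp}(1).$$
For $y\geq1$ we have $|\lambda_{\pp}'/\lambda_{\pp}|\leq2\log\Nm\pp$, so $\lambda_{\pp}(1)\leq\Nm\pp^{2\eta}\lambda_{\pp}(1+\eta)$. Comparing Euler factors,
$$L(1+\eta,\chi)\prod_{\pp\mid\ff_0}\lambda_{\pp}(1+\eta)\leq\mathcal Z.$$
Now use Lemma \ref{Lvalues} and the bound $\Nm(\fd\ff_0^2)\leq4^n$. The number of conjugacy classes with the given trace and signature is at most
\begin{equation}\label{classes}
4w_E\,4^{n\eta}D^{(1+\eta)/2}\mathcal Z\prod_j\frac{\sin(\pi x_j)}{\pi}.
\end{equation}

This bound is the same for all $2^n$ signatures. For $0<x<1$, the inequality $e^{-x}\leq1/(1+x)$ and the alternating partial fraction expansion of $\pi/\sin(\pi x)$ give
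$$\frac{e^{-x}}{x}+\frac{e^{-(1-x)}}{1-x}\leq\frac1x-\frac1{1+x}+\frac1{1-x}-\frac1{2-x}\leq\frac{\pi}{\sin(\pi x)}.$$
So when we multiply \eqref{oneclass} by \eqref{classes} and sum over signatures, the sines cancel. Each trace contributes at most $4w_Ee^n4^{n\eta}D^{(1+\eta)/2}\mathcal Z$. A root of unity of degree at most $2n$ has order at most $8n^2$. Hence $w_E\leq8n^2$, and there are at most $32n^4$ traces.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist} in case (a)]
Take $\eta=\frac16$, so that $\mathcal Z\leq\zeta(7/6)^n\leq7^n$. Using $D\geq10^{6n}$, with \eqref{dim} and Lemmas \ref{cuspcount} and \ref{ellcount}, we find
$$\frac{N_C}{V}\leq\frac12\Bigl(\frac{7c}{10^{5/2}}\Bigr)^n<\frac12,\qquad
\frac{N_E}{V}\leq2^9n^6\Bigl(\frac{7\cdot4^{1/6}ce}{10^{11/2}}\Bigr)^n<\frac{2^9n^6}{600^n}<\frac12,$$
for every $n\geq2$.
\end{proof}

\section{Fields of odd narrow class number}

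In case (b) the root discriminant may be small, and we cannot afford to bound $\mathcal Z$ by $\zeta(1+\eta)^n$. However, the primes of small norm that make $\mathcal Z$ large also make $D$ large. In this section, implied constants are effective and depend only on $\eta$.

\begin{lem}\label{odl}
Put $\Delta=D/60^n$. Then $\Delta\gg1$ and $\mathcal Z\ll D^{\eta}\Delta^{2/3}$.
\end{lem}
\begin{proof}
We use the unconditional inequality of Odlyzko and Poitou \cite{Po}, \cite[\S 2]{Od}, with the test function $G(x)=e^{-(x/T)^2}/\cosh(x/2)$. For a totally real field it reads
$$\log D\geq nA_T-4\int_0^{\infty}e^{-(x/T)^2}dx+\sum_{\pp,\,m\geq1}\frac{4\log\Nm\pp}{1+q}\,e^{-(\log q/T)^2},$$
where $q=\Nm\pp^m$ and
$$A_T=\gamma_0+\log8\pi+\frac{\pi}{2}-\int_0^{\infty}(1-G(x))\Bigl(\frac1{2\sinh(x/2)}+\frac1{2\cosh(x/2)}\Bigr)dx.$$
Here $\gamma_0$ is Euler's constant. As $T\rightarrow\infty$, the last integral tends to $\log2+\frac{\pi}2-1$. So $A_T$ tends to $\log(4\pi e^{1+\gamma_0})$, which exceeds $\log60$.

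Without its exponential factor, the term indexed by $(\pp,m)$ is at least $\frac83\log2$ times $1/(mq)$, and $\frac83\log2>\frac32$. We may therefore choose $T$, depending only on $\eta$, so that
$$\log\Delta\geq\frac32\sum_{q\leq e^{1/\eta}}\frac1{mq}-O(1).$$
In particular $\Delta\gg1$. For the remaining prime powers, Lemma \ref{Lvalues} gives
$$\sum_{q>e^{1/\eta}}\frac1{mq^{1+\eta}}\leq-\eta\,\frac{\zeta_F'}{\zeta_F}(1+\eta)\leq\frac{\eta}2\log D+2.$$
The sum of these two sums bounds $\log\mathcal Z$ from above.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exist} in case (b)]
Take $\eta=10^{-3}$. By \eqref{dim}, the second bound of Lemma \ref{cuspcount}, and Lemmas \ref{ellcount} and \ref{odl},
\begin{align*}
\frac{N_C+N_E}{V}&\ll n^6(59.03)^n4^{n\eta}D^{2\eta-1}\Delta^{2/3}\\
&=n^6\Bigl(\frac{59.03}{60}\,(4\cdot60^3)^{\eta}\Bigr)^n\Delta^{3\eta-1/3}D^{-\eta}.
\end{align*}
The quantity in the large brackets is less than $0.998$, and $\Delta^{3\eta-1/3}\ll1$. So the ratio is $O(D^{-\eta})$, with an absolute implied constant. We choose $D_0$ so that it is less than $1$ for $D\geq D_0$.
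\end{proof}

This completes the proof of Proposition \ref{exist}, and hence of Theorem \ref{main}.

\end{document}
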